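# Exact orthogonalization and free position of subalgebras in II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa proved that a finite subset of a II₁ factor can be conjugated to be approximately orthogonal to any subalgebra $Q$ of uniform infinite index. We prove that it can be made exactly orthogonal, with a linear stability estimate in the rank metric. Popa also asked whether orthogonality to $Q^\omega$ can be improved to 2-independence or to freeness. We show that the answer is negative in general, even in $L\mathbb F_\infty$. We then give a necessary and sufficient condition for freeness when $Q$ is a Cartan subalgebra, and when the algebras involved have diffuse relative commutants. The proof also shows that ultraproducts of separable full II₁ factors are full.

## 1. Introduction

Subalgebras are unital von Neumann subalgebras, and *separable* means having separable predual. We write $(N)_1$ for the unit ball of $N$, and $\operatorname{rk}(x)$ for the trace of the support projection of $x$. An element is *centered* if its trace is zero. We fix a free ultrafilter $\omega$ on $\mathbb N$ and write $\mathbf M=\prod_\omega M_n$, $\mathbf Q=\prod_\omega Q_n$, and so on.

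Subalgebras $A,B$ are *$k$-independent* if $\tau(a_1b_1\cdots a_jb_j)=0$ for all $1\le j\le k$ and all centered $a_i\in A$, $b_i\in B$. The case $k=1$ is orthogonality, written $A\perp B$. Independence of all orders is freeness.

### Previous results

Popa's theorem [P19, Theorem 1.1] concerns irreducible subfactors $P_n\subset M_n$ with $\mathbf P\not\prec_{\mathbf M}\mathbf Q$. For every separable $B\subset\mathbf M$, it gives a unitary $u\in\mathbf P$ with $uBu^*\perp\mathbf Q$. It follows by diagonalization from this local form [P19, Lemma 2.3]:

> If $P$ is an irreducible subfactor of a II₁ factor $M$ and $P\not\prec_MQ$, then for every finite $F\subset M$ and $\varepsilon>0$ there is $u\in\mathcal U(P)$ with $\|E_Q(uxu^*)-\tau(x)\|_2<\varepsilon$ for all $x\in F$.

Jeong [J] extended this approximate statement to completely positive maps. Exact statements, with $u\in\mathcal U(M)$, are known in the following cases.

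* $Q$ is finite dimensional. This is due to Houdayer and Ioana [HI, Theorem H]; see [PS, D] for higher orders.
* $Q'\cap M$ is diffuse. Wen, Fang and Yao [WFY] find a finite partition of unity with $p_ixp_i=\tau(x)p_i$ for $x\in F$, and one conjugates it into $Q'\cap M$.
* $Q$ is a subfactor with $M\not\prec_MQ$, and $F$ is a single projection. This follows from the carpenter theorem of Bisch and Cáceres [BC].

In the introduction of [P19], Popa asks whether $uBu^*$ can be made $k$-independent of $Q^\omega$ for $k\ge2$, or even free from it. Freeness from a *separable* algebra can always be achieved [P95]. Freeness of certain nonseparable algebras is known in ultrapowers of free products [HI] and in matrix ultraproducts [JK]. To my knowledge, the general question has remained open.

### New results

**Theorem A (exact orthogonalization).** *Let $M$ be a II₁ factor and $Q\subset M$ a subalgebra with $M\not\prec_MQ$.*

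1. *For every finite $F\subset M$ there is $u\in\mathcal U(M)$ with $E_Q(uxu^*)=\tau(x)1$ for all $x\in F$.*
2. *Let $x_1,\dots,x_m\in M$ be self-adjoint, centered and orthonormal, with $\|x_k\|\le\kappa$. Put*
$$\mathcal E(u)=\Big(\sum_k\|E_Q(ux_ku^*)\|_2^2\Big)^{1/2}.$$
*For every $u_0\in\mathcal U(M)$ there is $u\in\mathcal U(M)$ with*
$$\mathcal E(u)=0,\qquad \operatorname{rk}(u-u_0)\le3\kappa\sqrt m\,\mathcal E(u_0).$$
3. *Let $P\subset M$ be an irreducible subfactor with $P\not\prec_MQ$, and let $\varepsilon>0$. The unitary in (1) can be chosen so that $\operatorname{rk}(u-u_0)<\varepsilon$ for some $u_0\in\mathcal U(P)$.*

Part (3) strengthens the local form of Popa's theorem under the same hypotheses. One cannot require $u\in P$ (Remark 3.4). The proofs of (1) and (2) do not use Popa's theorem.

An *average* on $M$ is a finite convex combination of inner automorphisms. Define
$$\alpha(Q\subset M)=\inf_{T\text{ an average}}\ \sup_{a\in(Q)_1}\|T(a)-\tau(a)\|_2 .$$
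For separable $M$, this vanishes exactly when $Q^\omega\perp M'\cap M^\omega$ (Lemma 2.1). In particular it vanishes for every $Q$ if $M$ is full, that is, if $M$ does not have property Gamma.

**Theorem B (free position).** *Let $M_n$ be II₁ factors and $Q_n\subset M_n$ subalgebras such that $\mathbf Q'\cap\mathbf M$ is diffuse. The following are equivalent.*

1. $\lim_\omega\alpha(Q_n\subset M_n)=0$.
2. *Some diffuse subalgebra of $\mathbf M$ is 2-independent of $\mathbf Q$.*
3. *For every separable $B\subset\mathbf M$ with $B'\cap\mathbf M$ diffuse, there is $u\in\mathcal U(\mathbf M)$ such that $uBu^*$ is free from $\mathbf Q$.*

*In that case, the conclusion of (3) also holds for every ultraproduct $B=\prod_\omega B_n$ with $B'\cap\mathbf M$ diffuse and $\lim_\omega\alpha(B_n\subset M_n)=0$.*

For separable $B$, the condition on $B'\cap\mathbf M$ is automatic if $B$ is amenable or if all $M_n$ have property Gamma. The last assertion shows, for example, that the ultrapowers of any two masas of a separable full factor can be put in free position.

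For Cartan subalgebras no condition on $B'\cap\mathbf M$ is needed.

**Theorem C.** *Let $A$ be a Cartan subalgebra of a separable II₁ factor $M$. Every separable $B\subset M^\omega$ has a unitary conjugate free from $A^\omega$ if and only if $M'\cap A^\omega=\mathbb C$, that is, the associated equivalence relation is strongly ergodic. In that case, for each such $B$ there is a Haar unitary in $M^\omega$ free from $A^\omega\vee B$.*

Central sequences are not the only obstruction.

**Theorem D.** *There is an irreducible subfactor $Q\subset M=L\mathbb F_\infty$ of infinite index such that no subalgebra $B\ne\mathbb C$ of $M^\omega$ is 2-independent of $Q^\omega$.*

Thus Popa's question has a negative answer even for full factors. It also follows that diffuseness of $\mathbf Q'\cap\mathbf M$ in Theorem B cannot be weakened to uniform infinite index.

The main tool for Theorem B gives a further result, which answers [KE, Problem 15] in the negative.

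**Theorem E.** *For every $\varepsilon>0$ there is $m$ such that every separable full II₁ factor $N$ contains unitaries $v_1,\dots,v_m$ with*
$$\Big\|\frac1m\sum_kv_kxv_k^*-\tau(x)\Big\|_2\le\varepsilon\|x\|\qquad(x\in N).$$
*Consequently, no ultraproduct of separable full II₁ factors has property Gamma.*

I do not know whether the condition on $B'\cap\mathbf M$ in Theorem B(3) can always be dropped. The freeness results do not constrain $u$ to lie in a prescribed subfactor.

## 2. Preliminaries

### Semicircular elements

Let $\eta$ be a linear map on an algebra $N$, and let $\pi\in NC_2(k)$ be a noncrossing pairing. In the formal word $sz_1sz_2\cdots sz_k$, repeatedly replace $szs$ by $\eta(z)$ whenever two consecutive letters $s$ are paired by $\pi$. Call the resulting element $\eta_\pi(z_1,\dots,z_k)\in N$.

Let $c$ be a standard semicircular element free from $N$. Let $w=\sum_ix_icy_i$ be a self-adjoint finite sum with $x_i,y_i\in N$. The free Wick formula [S] states that
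$$E_N(wz_1\cdots wz_k)=\sum_{\pi\in NC_2(k)}\eta_\pi(z_1,\dots,z_k),\qquad \eta(z)=\sum_{i,j}x_i\tau(y_izx_j)y_j. \tag{2.1}$$
For $w=c$ we have $\eta=\tau$. Formula (2.1) has the following consequence.

**(W)** If $\eta=\tau$ on a subalgebra $N_0\subset N$, then $w$ is a standard semicircular free from $N_0$, and $E_N(W^*(N_0,w))=N_0$.

### Diagonalization

Consider countably many functions $\Phi_i(s)=\sup_a|f_i(s,a)|$ of $s\in\mathbf M$. Here $f_i$ is a polynomial in traces of words in $s$, $s^*$, fixed elements of $\mathbf M$, and finitely many variables $a$. Each variable ranges over the unit ball of a given ultraproduct subalgebra.

Each $\Phi_i(s)$ is the limit along $\omega$ of the same expression computed in $M_n$. The usual diagonal argument (countable saturation) therefore gives:

**(D)** If a bounded sequence of self-adjoint, respectively unitary, elements $s_j$ satisfies $\Phi_i(s_j)\to0$ for every $i$, then some self-adjoint, respectively unitary, $s$ satisfies $\Phi_i(s)=0$ for every $i$.

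Boundedness can be dropped if the $s_j$ are self-adjoint and converge in moments to the standard semicircle law. Indeed, let $s_j'$ be $s_j$ truncated to $[-2,2]$. Weak convergence of the distributions and boundedness of each moment give $\|s_j-s_j'\|_p\to0$ for all $p<\infty$. By Hölder's inequality we may replace $s_j$ by $s_j'$.

Two standard facts follow from (D). Any two Haar unitaries of $\mathbf M$ are conjugate. A separable $B\subset\mathbf M$ commutes with a Haar unitary if $B$ is hyperfinite, or if all $M_n$ have property Gamma.

**Lemma 2.1.** *For a separable II₁ factor $M$, we have $\alpha(Q\subset M)=0$ if and only if $Q^\omega\perp M'\cap M^\omega$.*

*Proof.* If $z\in M'\cap M^\omega$, $a\in Q^\omega$, and $T$ is an average on $M$, then $\tau(za)=\tau(zT(a))$. This proves the forward implication.

Conversely, let $(v_j)_{j\ge1}$ be $\|\cdot\|_2$-dense in $\mathcal U(M)$, and put
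$$T=\tfrac12\mathrm{id}+\sum_j2^{-j-2}(\operatorname{Ad}v_j+\operatorname{Ad}v_j^*).$$
This is a positive contraction on $L^2(M)$, so $\|(1-T)T^n\|\to0$. Take any centered $a_n\in(Q)_1$ and put $z_n=T^{2n}a_n$. Then
$$\sum_j2^{-j-2}\|[v_j,z_n]\|_2^2=\langle(1-T)z_n,z_n\rangle\to0 .$$
Hence $(z_n)\in M'\cap M^\omega$, and $\lim_\omega\|T^na_n\|_2^2=\lim_\omega\tau(a_n^*z_n)=0$. The $a_n$ were arbitrary and each $T^n$ is a norm limit of averages. So $\alpha(Q\subset M)=0$. ∎

## 3. Exact orthogonalization

We decrease $\mathcal E$ by reflections $1-2p$, at a rate proportional to $\tau(p)$. Ekeland's variational principle then takes the place of Popa's maximality argument.

The first lemma is an instance of Popa's local quantization technique.

**Lemma 3.1.** *Suppose $M\not\prec_MQ$, and let $\delta>0$. Every nonzero projection $e\in M$ dominates a nonzero projection $p$ with $\|E_Q(p)\|_2\le\delta\|p\|_2$. Any such $p$ satisfies*
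$$\|E_Q(pz)\|_2^2\le\delta\|z\|^2\tau(p)\qquad(z\in M).\tag{3.1}$$

*Proof.* The hypothesis means that $\mathcal H=L^2(\langle M,e_Q\rangle,\operatorname{Tr})$ has no nonzero $M$-central vector.

For a nonzero projection $f\in M$, the space $f\mathcal Hf$ then has no nonzero $fMf$-central vector $\zeta$. To see this, choose finitely many partial isometries $v_i$ with $v_i^*v_i\le f$ and $\sum v_iv_i^*=1$. The vector $\sum v_i\zeta v_i^*$ is $M$-central, and its compression by $f$ is $\zeta$.

Let $0\ne\xi\in f\mathcal Hf$. The vector of minimal norm in the closed convex hull of its unitary conjugates is central, hence zero. So some $v\in\mathcal U(fMf)$ satisfies $\operatorname{Re}\langle v\xi v^*,\xi\rangle<\frac12\|\xi\|^2$. We may assume that $v$ has finite spectrum, with spectral projections $f_i$. For $\xi_0=\sum f_i\xi f_i$ we have
$$\operatorname{Re}\langle v\xi v^*,\xi\rangle\ge\|\xi_0\|^2-\|\xi-\xi_0\|^2=2\|\xi_0\|^2-\|\xi\|^2 .$$
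Thus $\|\xi_0\|^2\le\frac34\|\xi\|^2$.

Start with $\xi=ee_Qe$ and iterate in each corner. This gives a finite partition $e=\sum p_i$ with $\sum\|p_ie_Qp_i\|_{\mathcal H}^2\le\delta^2\tau(e)$. Since $\|pe_Qp\|_{\mathcal H}=\|E_Q(p)\|_2$, one of the $p_i$ is as required.

For (3.1), put $b=E_Q(pz)$. Then $bb^*\le\|z\|^2E_Q(p)$, so $\|pb\|_2\le\|z\|\|E_Q(p)\|_2$. Therefore
$$\|b\|_2^2=\tau(b^*pz)\le\|pb\|_2\|pz\|_2\le\delta\|z\|^2\tau(p).\qquad∎$$

**Lemma 3.2.** *For every state $\varphi$ on a II₁ factor $M$, every finite $G\subset M$ and every $\delta>0$, there is a nonzero projection $e$ with $\|exe-\varphi(x)e\|\le\delta$ for all $x\in G$.*

*Proof.* The C\*-algebra $M$ is unital, simple and infinite dimensional. By Glimm's lemma its pure states are weak\* dense in its state space. The Akemann–Anderson–Pedersen excision theorem, applied to a pure state close to $\varphi$, gives a positive $h$ of norm one with $\|h(x-\varphi(x))h\|\le\delta/4$ for $x\in G$. Both results are in [BO, §1.4]. Take $e=1_{[1/2,1]}(h)$. ∎

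Now let $x_1,\dots,x_m$ be as in Theorem A(2), and note that $\kappa\ge1$. Fix $u$ with $\mathcal E:=\mathcal E(u)>0$. Put $y_k=ux_ku^*$ and $q_k=E_Q(y_k)$. For a state $\varphi$, define
$$\Gamma(\varphi)=\sum_k\big(\operatorname{Re}\varphi(y_kq_k)-\varphi(y_k)\varphi(q_k)\big).$$

**Lemma 3.3.** *Some state $\varphi$ satisfies $\Gamma(\varphi)\ge\mathcal E/(8\kappa\sqrt m)$.*

*Proof.* Choose $l$ with $\|q_l\|\ge\mathcal E/\sqrt m$. Choose a state $\psi=\psi\circ E_Q$ with $|\psi(q_l)|=\|q_l\|$. Put $\theta=\pm\kappa^{-1}\tau(y_l\,\cdot\,)$, with sign opposite to that of $\psi(q_l)$. Both $\tau+\theta$ and $\tau-\theta$ are states. Hence so are
$$\varphi_+=\tfrac12(\psi+\tau+\theta),\qquad\varphi_-=\tau-\tfrac12\theta .$$

Consider the vectors in $\mathbb R^m$
$$\lambda=(\psi(q_k))_k=(\psi(y_k))_k,\qquad\beta=(\theta(y_k))_k,\qquad\gamma=(\theta(q_k))_k .$$
By orthonormality, $|\beta|\le1$ and $\lambda\cdot\beta=-\|q_l\|/\kappa$. Since $\tau(y_lq_k)=\tau(q_lq_k)$, we have
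$$|\gamma|\le\|q_l\|_2\,\mathcal E\le\min(\mathcal E,\mathcal E^2).$$
Also $\sum\psi(y_kq_k)=\sum\psi(q_k^2)\ge|\lambda|^2$ and $\sum\tau(y_kq_k)=\mathcal E^2$. It follows that
$$
\begin{aligned}
\Gamma(\varphi_+)+\Gamma(\varphi_-)
&\ge\tfrac12|\lambda|^2+\tfrac32\mathcal E^2-\tfrac14(\lambda+\beta)\cdot(\lambda+\gamma)-\tfrac14\beta\cdot\gamma\\
&=\tfrac14\big(|\lambda|^2-\lambda\cdot\gamma\big)+\tfrac32\mathcal E^2-\tfrac12\beta\cdot\gamma+\frac{\|q_l\|}{4\kappa}\\
&\ge\Big(-\tfrac1{16}+\tfrac32-\tfrac12\Big)\mathcal E^2+\frac{\|q_l\|}{4\kappa}
\ \ge\ \frac{\mathcal E}{4\kappa\sqrt m}.
\end{aligned}
$$
One of $\varphi_+,\varphi_-$ is as required. ∎

**Proof of Theorem A.** Put $C=3\kappa\sqrt m$ and take $\varphi$ from Lemma 3.3. Given $\delta>0$, apply Lemma 3.2 to the elements $y_k,q_k,y_kq_k$ to get $e$. Take $p\le e$ from Lemma 3.1 and put $v=1-2p$. Then
$$\Delta_k:=vy_kv-y_k=-2\big(py_k(1-p)+(1-p)y_kp\big).$$
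By (3.1), $\|E_Q(\Delta_k)\|_2^2\le16\delta\kappa^2\tau(p)$. By the choice of $e$,
$$\sum_k\tau(q_k\Delta_k)=-4\sum_k\big(\operatorname{Re}\tau(py_kq_kp)-\tau(py_kp\cdot pq_kp)\big)=\big(-4\Gamma(\varphi)+O(\delta)\big)\tau(p).$$
The implied constant depends only on $m$ and $\kappa$. For small $\delta$ we obtain
$$\mathcal E(vu)^2=\sum_k\|q_k+E_Q(\Delta_k)\|_2^2\le\mathcal E^2-\big(8\Gamma(\varphi)-O(\delta)\big)\tau(p)\le\mathcal E^2-\frac{2\mathcal E\tau(p)}C .$$
Taking square roots, we have shown that whenever $\mathcal E(u)>0$, there is a unitary $u'=vu\ne u$ with
$$C\mathcal E(u')+\operatorname{rk}(u'-u)\le C\mathcal E(u).\tag{3.2}$$

The metric $d(u,u')=\operatorname{rk}(u-u')$ on $\mathcal U(M)$ satisfies $\|u-u'\|_2\le2d(u,u')^{1/2}$. So $\mathcal E$ is $d$-continuous.

The metric $d$ is complete. Indeed, suppose $\sum d(u_j,u_{j+1})<\infty$. Then $u_j$ converges in $\|\cdot\|_2$ to a unitary $u$. The support of $u-u_n$ lies under the join of the supports of $u_{j+1}-u_j$ for $j\ge n$. Hence $d(u,u_n)\to0$.

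Ekeland's principle [E], applied to the function $C\mathcal E\ge0$, gives a unitary $u$ such that
$$C\mathcal E(u)+d(u,u_0)\le C\mathcal E(u_0),\qquad C\mathcal E(u')+d(u',u)>C\mathcal E(u)\quad\text{for all }u'\ne u.$$
By (3.2), $\mathcal E(u)=0$. This proves (2).

For (1), apply (2) to an orthonormal basis of the real span of the centered real and imaginary parts of the elements of $F$. For (3), first use the local form of Popa's theorem to choose $u_0\in\mathcal U(P)$ with $C\mathcal E(u_0)<\varepsilon$. ∎

**Remark 3.4.** Let $Q=L^\infty(\{\pm1\}^{\mathbb F_2})$, with coordinate functions $x_g$. Put $M=Q\rtimes\mathbb F_2$ and $P=L\mathbb F_2$. Then $P$ is irreducible and $P\not\prec_MQ$. For every unitary $u=\sum c_gu_g\in P$,
$$E_Q(ux_eu^*)=\sum_g|c_g|^2x_g\ne0=\tau(x_e).$$
So the unitary in Theorem A(3) cannot always be taken in $P$.

## 4. Averaging with a bounded number of unitaries

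The essential point of the next proposition is that $m$ depends only on $\varepsilon$.

**Proposition 4.1.** *For every $\varepsilon>0$ there is $m=m(\varepsilon)$ with the following property. Let $N$ be a II₁ factor, let $r\ge1$, and let $T,T'$ be averages on $\mathbb M_r\otimes N$. Then there are $v_1,\dots,v_m\in\mathcal U(N)$ such that $S=\frac1m\sum\operatorname{Ad}v_k$ is self-adjoint on $L^2(N)$ and*
$$\|SE_N(a)\|_2^2\le\min\big(\|Ta\|_2,\|T'a\|_2\big)+\varepsilon\qquad\big(a\in(\mathbb M_r\otimes N)_1\big).$$

We use the existence of quantum expanders [H, Pi]. There is an integer $\ell$ such that, for all sufficiently large $n$, the algebra $\mathbb M_n$ contains unitaries $u_1,\dots,u_\ell$ with
$$\Big\|\frac1\ell\sum_iu_ixu_i^*\Big\|_2\le\frac12\|x\|_2\qquad\text{for all centered }x\in\mathbb M_n.\tag{4.1}$$

*Proof.* Write $\frac12(T+T')=\sum_v\lambda_v\operatorname{Ad}v$. For $z\in N$ put
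$$\mathcal D(z)=\Big(\sum_v\lambda_v\|[v,1\otimes z]\|_2^2\Big)^{1/2}.$$
This is a seminorm, and $\mathcal D(z)\le2\|z\|_2$.

Let $(h_k)$ be the finite list of real and imaginary parts of the elements $(\lambda_v/r)^{1/2}v_{ij}$, where the $v_{ij}\in N$ are the matrix entries of $v$. Unitarity of $v$ and the parallelogram law give
$$\sum_kh_k^2=1,\qquad\mathcal D(z)^2=\sum_k\|[h_k,z]\|_2^2 .$$
Put $\delta=\varepsilon/12$.

**Step 1.** *There is $K=K(\delta)$ with the following property. For every abelian $A\subset N$, some self-adjoint $w\in C^*(1,(h_k))$ with $\|w\|\le K$ satisfies*
$$\mathcal D(a)\le\|[w,a]\|_2+\delta\qquad(a\in(A)_1).$$

This is a quantitative form of the classical fact that a generic vector has maximal spectral type.

Write $A=C(X)$. Left and right multiplication define a representation of $C(X\times X)$ on $L^2(N)$. Define measures $\mu_{kl}$ by $\int a\otimes b\,d\mu_{kl}=\langle ah_kb,h_l\rangle$. Then $\mu=\sum_k\mu_{kk}$ is a probability measure, and the matrix $H=(d\mu_{kl}/d\mu)$ is almost everywhere positive semidefinite with trace one.

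Let $g_k$ be independent standard real Gaussians. Put $y=\sum g_kh_k$ and $\rho=\sum g_kg_lH_{kl}$. For $a\in A$,
$$\mathcal D(a)^2=\int|a(s)-a(t)|^2\,d\mu,\qquad\|[y,a]\|_2^2=\int|a(s)-a(t)|^2\rho\,d\mu.\tag{4.2}$$

At almost every point, $\rho$ is distributed as $\sum\nu_ig_i^2$, where the $\nu_i\ge0$ are the eigenvalues of $\operatorname{Re}H$ and have sum one. Hence, for $\gamma>0$,
$$\mathbb P(\rho<\gamma^2)\le\mathbb E\exp(1-\rho/\gamma^2)=\mathrm e\prod_i(1+2\nu_i/\gamma^2)^{-1/2}\le\mathrm e\,(1+2/\gamma^2)^{-1/2}\le2\gamma .$$
Moreover,
$$\mathbb E\,\tau(y^4)=2+\sum_{k,l}\tau(h_kh_lh_kh_l)\le2+\sum_{k,l}\|h_kh_l\|_2^2=3 .$$
By Fubini's theorem and Markov's inequality, some sample satisfies both $\mu\{\rho<\gamma^2\}\le6\gamma$ and $\tau(y^4)\le9$. For this sample, (4.2) gives
$$\mathcal D(a)^2\le\|[y/\gamma,a]\|_2^2+24\gamma\qquad(a\in(A)_1).$$
Let $w$ be $y/\gamma$ truncated to $[-K,K]$. Then $\|y/\gamma-w\|_2\le3/(\gamma^2K)$, so
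$$\mathcal D(a)\le\|[w,a]\|_2+5\sqrt\gamma+6/(\gamma^2K).$$
Choose first $\gamma$ and then $K$, both depending only on $\delta$.

**Step 2.** *There are a finite dimensional subfactor $F\subset N$ and a self-adjoint $w\in N$ with $\|w\|\le K$ such that*
$$\mathcal D(a)\le\|[w,a]\|_2+2\delta\qquad\text{for all self-adjoint }a\in(F'\cap N)_1.\tag{4.3}$$

Suppose not. Let $(w_j)$ be norm dense in the self-adjoint ball of radius $K$ of $C^*(1,(h_k))$. Put $F_0=\mathbb C$. Given $F_{j-1}$, choose a self-adjoint contraction $a_j\in F_{j-1}'\cap N$ with
$$\mathcal D(a_j)>\|[w_j,a_j]\|_2+2\delta .$$
Both sides are $\|\cdot\|_2$-continuous in $a_j$. We may therefore assume that $a_j$ has finite spectrum and spectral projections of rational trace. It then lies in a finite dimensional subfactor $G_j$ of the II₁ factor $F_{j-1}'\cap N$. Put $F_j=F_{j-1}\vee G_j$.

The elements $a_j$ commute with one another. Apply Step 1 to the algebra they generate to obtain $w$, and choose $j$ with $\|w-w_j\|<\delta/2$. Then $\mathcal D(a_j)\le\|[w_j,a_j]\|_2+2\delta$, a contradiction.

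**Step 3.** Enlarging $F$ preserves (4.3), so we may take $u_1,\dots,u_\ell\in F$ satisfying (4.1). Write $w=K\operatorname{Re}u_0$ with $u_0$ unitary, and put
$$t(z)=\max_{0\le i\le\ell}\|[u_i,z]\|_2 .$$
Let $z\in N$ be a self-adjoint contraction, and let $a=E_{F'\cap N}(z)$. Since $L^2(N)=L^2(F)\otimes L^2(F'\cap N)$, inequality (4.1) gives $\|z-a\|_2\le2t(z)$. By (4.3),
$$\mathcal D(z)\le\|[w,z]\|_2+(2K+2)\|z-a\|_2+2\delta\le(5K+4)t(z)+2\delta .\tag{4.4}$$

The map
$$S_0=\frac1{4\ell+4}\sum_{i=0}^\ell\big(2\,\mathrm{id}+\operatorname{Ad}u_i+\operatorname{Ad}u_i^*\big)$$
is a positive contraction on $L^2(N)$. For $S=S_0^q$, the spectral theorem gives
$$t(Sz)^2\le(4\ell+4)\langle(1-S_0)S_0^{2q}z,z\rangle\le\frac{4\ell+4}{2q+1}.$$
Choose $q$, depending only on $\delta$, so that (4.4) gives $\mathcal D(Sz)\le3\delta$. Taking real and imaginary parts, we get $\mathcal D(Sz)\le\varepsilon/2$ for all $z\in(N)_1$. The map $S$ is a uniform average of $m=(4\ell+4)^q$ inner automorphisms.

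Finally, let $a\in(\mathbb M_r\otimes N)_1$ and put $z=S^2E_N(a)$. Then $\|T^*z-z\|_2\le\sqrt2\,\mathcal D(z)\le\varepsilon$. Therefore
$$\|SE_N(a)\|_2^2=\langle z,a\rangle\le|\langle z,Ta\rangle|+\varepsilon\le\|Ta\|_2+\varepsilon .$$
The same estimate holds for $T'$. ∎

**Proof of Theorem E.** By Lemma 2.1, there is an average $T$ on $N$ with $\|Ta\|_2\le\varepsilon^2/8$ for all centered contractions $a$. Apply Proposition 4.1 with $r=1$, $T'=T$ and tolerance $\varepsilon^2/8$. This gives $\|Sa\|_2\le\varepsilon/2$ for such $a$. The stated inequality follows, since $\|x-\tau(x)\|\le2\|x\|$.

Because $m$ does not depend on $N$, the inequality passes to ultraproducts. With $\varepsilon=\frac12$, every centered unitary $x$ of the ultraproduct satisfies $\max_k\|[v_k,x]\|_2\ge\frac12$. This excludes property Gamma. ∎

## 5. Proof of Theorem B

For (3)⇒(2), take $B$ generated by a Haar unitary.

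For (2)⇒(1), let $v$ be a Haar unitary in the given diffuse algebra. For centered $a\in\mathbf Q$, the elements $v^jav^{-j}$ are pairwise orthogonal. Hence
$$\Big\|\frac1k\sum_{j=1}^kv^jav^{-j}-\tau(a)\Big\|_2\le k^{-1/2}\qquad(a\in(\mathbf Q)_1).$$
Lifting $v$ to a sequence of unitaries gives $\lim_\omega\alpha(Q_n\subset M_n)\le k^{-1/2}$ for every $k$.

Now assume (1), and let $B$ be of either kind in the statement. After conjugating $B$, we may assume that a single Haar unitary $h$ commutes with both $\mathbf Q$ and $B$.

There are averages $T_n,T_n'$ on $M_n$ whose ultraproducts agree with $\tau$ on $\mathbf Q$ and on $B$, respectively. For $\mathbf Q$, and for an ultraproduct $B$, this is the hypothesis. For separable $B$, apply Dixmier's averaging theorem to the $n$-th coordinates of the first $n$ elements of a dense sequence in $B$.

**Step 1: choice of permutations.** Fix $\varepsilon>0$ and an integer $d\ge2$. Put $m=m(\varepsilon)$ and $L=2md$. For some $r$, there are $r\times r$ permutation matrices $\sigma_{il}$, for $i\le m$ and $l\le d$, with the following two properties.

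(a) Each $P_i=\frac1d\sum_l\sigma_{il}$ satisfies $\|P_i-J\|\le3/\sqrt d$, where $J$ is the projection onto the constant vectors.

(b) Each nontrivial reduced word of length at most $d$ in the $\sigma_{il}^{\pm1}$ fixes at most a proportion $L^{-d-1}$ of the $r$ points.

Indeed, independent uniform permutations have both properties with probability tending to one as $r\to\infty$. For (b), this is Nica's asymptotic freeness theorem [N]. For (a), we use the theorem of Bordenave and Collins [BoC]: on the complement of the constants, the norm of a polynomial in independent uniform permutations converges in probability to its norm in the regular representation of the free group. For $P_i$ the limit is $2\sqrt{d-1}/d$.

**Step 2: an approximate semicircular element.** Choose a unital system of $r\times r$ matrix units in $\mathbf M$ whose diagonal projections lie in $W^*(h)$. Lift it to the $M_n$. Then $M_n=\mathbb M_r\otimes N_n$ and $\mathbf M=\mathbb M_r\otimes\mathbf N$. Both $\mathbf Q$ and $B$ lie in the block diagonal algebra $\mathbf C=\ell^\infty_r\otimes\mathbf N$.

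Apply Proposition 4.1 in each coordinate. We obtain $v_1,\dots,v_m\in\mathcal U(\mathbf N)$ such that $S=\frac1m\sum\operatorname{Ad}v_i$ is self-adjoint and
$$\|SE_{\mathbf N}(z)\|_2\le\sqrt\varepsilon\qquad\text{for every centered contraction }z\in\mathbf Q\cup B.$$
Note that $m$ was fixed before $r$ was chosen.

Let $U$ run over the indexed family of $L$ unitaries $(\sigma_{il}\otimes v_i)^{\pm1}$. Each of them normalizes $\mathbf C$. Put
$$s=L^{-1/2}\sum_UU,\qquad\eta=\frac1L\sum_U\operatorname{Ad}U\big|_{\mathbf C}.$$
On $L^2(\mathbf C)=\ell^2_r\otimes L^2(\mathbf N)$ we have
$$\eta=\frac1{2m}\sum_i\big(P_i\otimes\operatorname{Ad}v_i+P_i^*\otimes\operatorname{Ad}v_i^*\big).$$
By (a), this operator is within $3/\sqrt d$ of $J\otimes S=SE_{\mathbf N}$. Thus
$$\|\eta(z)-\tau(z)\|_2\le\gamma:=2\sqrt\varepsilon+3/\sqrt d\qquad\big(z\in(\mathbf Q)_1\cup(B)_1\big).\tag{5.1}$$

**Step 3: moments.** We count closed walks, as in the Kesten–McKay law. For $k\le d$ and $z_1,\dots,z_k\in(\mathbf C)_1$,
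$$\tau(sz_1\cdots sz_k)=L^{-k/2}\sum_{U_1,\dots,U_k}\tau(U_1z_1\cdots U_kz_k).$$
Each summand has the form $\tau(\sigma z)$, where $z\in(\mathbf C)_1$ and $\sigma$ is the product of the corresponding permutations. Its modulus is at most the proportion of fixed points of $\sigma$. By (b), the words that are nontrivial in the free group contribute at most $1/L$ in total.

The trivial words form the union of sets $W_\pi$ over $\pi\in NC_2(k)$. Here $W_\pi$ consists of the words whose $\pi$-paired letters are formal inverses. For $\pi\ne\pi'$, the graph $\pi\cup\pi'$ has at most $k/2-1$ components, so $|W_\pi\cap W_{\pi'}|\le L^{k/2-1}$. The normalized sum over $W_\pi$ equals $\tau(\eta_\pi(z_1,\dots,z_k))$. Therefore
$$\tau(sz_1\cdots sz_k)=\sum_{\pi\in NC_2(k)}\tau\big(\eta_\pi(z_1,\dots,z_k)\big)+O_k(1/L).$$

Call $(z_j)$ *alternating* if $z_j\in(\mathbf Q)_1$ for odd $j$ and $z_j\in(B)_1$ for even $j$. Set $z_0=1$. An innermost pair of $\pi$ produces a factor $z_{j-1}\eta(z_j)z_{j+1}$. Replace it by $\tau(z_j)z_{j-1}z_{j+1}$.

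The shorter word is again alternating, because $z_{j-1}$ and $z_{j+1}$ lie in the same algebra. The error is at most $\gamma$, by (5.1) and because $\eta$ is contractive in both $\|\cdot\|$ and $\|\cdot\|_2$.

Let $c$ be a standard semicircular free from $\mathbf M$. Induction and (2.1) now give
$$\tau(sz_1\cdots sz_k)=\tau(cz_1\cdots cz_k)+O_k(\gamma+1/L),$$
uniformly over alternating tuples.

**Step 4: the unitary.** Let $\varepsilon\to0$ and $d\to\infty$. Taking all $z_j=1$ shows that $s$ converges in moments to the semicircle law. We can therefore apply (D), using a countable dense subset of $(B)_1$ if $B$ is separable. We obtain a standard semicircular $s\in\mathbf M$ with
$$\tau(sz_1\cdots sz_k)=\tau(cz_1\cdots cz_k)$$
for all $k$ and all alternating tuples.

Inserting an even number of consecutive entries equal to $1$ preserves alternation. So the identity persists when $s,c$ are replaced by $f(s),f(c)$, for any odd polynomial $f$. The function $\operatorname{sgn}$ is a pointwise limit of odd polynomials that are uniformly bounded on $[-2,2]$. Hence the identity also holds for the symmetries $u=\operatorname{sgn}(s)$ and $\operatorname{sgn}(c)$.

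The latter is centered and free from $\mathbf M$. Consequently
$$\tau(ua_1ub_1\cdots ua_jub_j)=0$$
for all $j\ge1$ and all centered $a_i\in\mathbf Q$, $b_i\in B$. Thus $uBu$ is free from $\mathbf Q$. ∎

## 6. Proof of Theorem C

Necessity follows from the implication (2)⇒(1) of Theorem B and Lemma 2.1.

Assume $M'\cap A^\omega=\mathbb C$. The expectation $E_{A^\omega}$ commutes with $\operatorname{Ad}v$ for every $v$ in the normalizer $\mathcal N_M(A)$. It therefore maps $M'\cap M^\omega$ into $M'\cap A^\omega=\mathbb C$. By Lemma 2.1 and Theorem B, there is a standard semicircular $x\in M^\omega$ free from $A^\omega$.

**Step 1.** *For every finite $V\subset\mathcal N_M(A)$ and $\delta>0$, there is a self-adjoint $w\in M$ with $\|w\|\le2$ and*
$$|\tau(wy)|\le\delta,\qquad|\tau(wywy')-\tau(y)\tau(y')|\le\delta\qquad\big(y,y'\in(A)_1V\big).\tag{6.1}$$

It suffices to find such a $w$ in $M^\omega$, with a smaller error, for all $y,y'\in(A^\omega)_1V=V(A^\omega)_1$. We can then take a suitable coordinate.

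Identify $A$ with $L^\infty[0,1]$. Let $p_1,\dots,p_r$ be the partition into intervals of equal length. Let $\epsilon_{ij}=\epsilon_{ji}$ be uniform random signs, independent for $i\le j$. Put
$$g=\sum_{i,j}\epsilon_{ij}\,p_i\otimes p_j,\qquad w=\sum_{i,j}\epsilon_{ij}\,p_ixp_j .$$
Over $A^\omega$, the map $\eta$ of (2.1) is $\eta(a)=\sum_{i,j}p_i\tau(p_ja)=\tau(a)$. So $\|w\|=2$ by (W).

Fix $v,v'\in V$. By freeness, $b\otimes b'\mapsto b'xb$ is an isometry from $L^2(A^\omega)\otimes L^2(A^\omega)$ into $L^2(M^\omega)$. Hence
$$\beta_1(b\otimes b')=\tau(b'xb\,v),\qquad\beta_2(b\otimes b')=\tau(b'xb\,vxv')$$
define bounded functionals that do not depend on $r$ or on the signs. For $a,a'\in A^\omega$, expansion gives
$$\tau(wav)=\beta_1\big((a\otimes1)g\big),\qquad\tau(w\,av\,w\,v'a')=\beta_2\big((a\otimes a')G\big),$$
where $G=g\cdot(\operatorname{Ad}v\otimes\operatorname{Ad}v'^*)(g)$. As a function, $G(s,t)=g(s,t)g(\phi s,\phi't)$ for measure preserving transformations $\phi,\phi'$.

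Let $e,e'\in A$ be the indicators of the fixed point sets of $\phi,\phi'$. Since $A$ is maximal abelian, $E_A(v)=ev$ and $E_A(v')=v'e'$. By freeness of $x$,
$$\beta_2(ae\otimes a'e')=\tau\big(x\,aE_A(v)\,x\,E_A(v')a'\big)=\tau(av)\tau(v'a').$$
Put $H=G-e\otimes e'=G(1-e\otimes e')$. It remains to make $\beta_2((a\otimes a')H)$ and $\beta_1((a\otimes1)g)$ uniformly small.

Regard $H$ as an integral kernel on $L^2[0,1]$. Its operator norm satisfies
$$\|H\|_{\rm op}^4\le\int H(s,t)H(s',t)H(s,t')H(s',t')\,ds\,ds'\,dt\,dt'.$$
For almost every quadruple, the four points lie in distinct orbits of the countable group generated by $\phi,\phi'$. When the integrand is nonzero, it is a product of eight values of $g$, and $(\phi s,\phi't)\ne(s,t)$. The unordered pair $\{s,t\}$ then differs from the other seven pairs that occur.

For large $r$, the sign attached to $\{s,t\}$ therefore occurs exactly once, and the integrand has expectation zero. By dominated convergence, $\|H\|_{\rm op}\to0$ in probability. The same argument gives $\|g\|_{\rm op}\to0$ in probability.

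For $\xi,\xi'\in A^\omega$ and contractions $a,a'$, taking conditional expectations onto $A$ gives
$$\big|(\tau\otimes\tau)\big((a\xi\otimes a'\xi')H\big)\big|\le\|H\|_{\rm op}\|\xi\|_2\|\xi'\|_2 .$$
Approximate the vector representing $\beta_2$ by finite sums of elementary tensors, and use $|H|\le1$. It follows that $\sup_{a,a'}|\beta_2((a\otimes a')H)|\to0$ in probability. The same holds for $\sup_a|\beta_1((a\otimes1)g)|$. Since $V$ is finite, (6.1) follows.

**Step 2.** *For every separable $B\subset M^\omega$, there is a self-adjoint $w\in M^\omega$ with $\|w\|\le2$ such that*
$$\tau(wy)=0,\qquad\tau(wywy')=\tau(y)\tau(y')\tag{6.2}$$
*for all $y,y'\in A^\omega\vee B$.*

Choose self-adjoint generators $b_j=(b_{j,n})_n$ of $B$. By Kaplansky's density theorem, we may take $b_{j,n}\in\operatorname{span}\mathcal N_M(A)$.

For each $n$ there are a finite set $V_n\subset\mathcal N_M(A)$ and a constant $C_n\ge1$ with the following property. Every product of at most $n$ elements of $(A)_1\cup\{b_{1,n},\dots,b_{n,n}\}$ is a linear combination of elements of $(A)_1V_n$, with coefficients of total modulus at most $C_n$.

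Apply Step 1 to $V_n$ and $\delta=1/(nC_n^2)$ to obtain $w_n$. Then $w=(w_n)$ satisfies (6.2) on the \*-algebra generated by $A^\omega$ and the $b_j$. By normality in each variable, it satisfies (6.2) on $A^\omega\vee B$.

**Step 3.** We pass from (6.2) to freeness by Lindeberg's replacement method; compare [K].

Put $N_0=A^\omega\vee B$. Using Step 2 repeatedly, choose $w_j$ satisfying (6.2) on $N_{j-1}$, and put $N_j=W^*(N_{j-1},w_j)$. Let $c_1,c_2,\dots$ be free standard semicirculars, free from $M^\omega$. Fix $d$. For $j\le d$, put
$$L_j=N_{j-1}*W^*(c_{j+1},\dots,c_d).$$

Both $c_j$ and $w_j$ satisfy (6.2) on $L_j$. For $c_j$ this is freeness. For $w_j$, test on elements of $N_{j-1}$ and on reduced words containing a letter from the second free factor. Such words are orthogonal to $M^\omega$, which settles every case except the one where $y,y'$ are both such words. In that case the two connecting letters have the form $nw_jn'$ with $n,n'\in N_{j-1}$, and they are centered by (6.2). So $\tau(w_jyw_jy')=0$ by freeness.

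Next, the elements
$$h_j=d^{-1/2}(w_1+\dots+w_{j-1}+c_{j+1}+\dots+c_d)\in L_j$$
are bounded in each $L^{2p}$, uniformly in $j$ and $d$. To see this, note that each summand has norm at most $2$ and is orthogonal to the algebra generated by the preceding ones. Let $\mu_i$ be $1$ plus the $2p$-th moment of the $i$-th unnormalized partial sum. On expanding, the terms linear in the last summand vanish. Hölder's inequality gives
$$\mu_i\le\mu_{i-1}+C_p\,\mu_{i-1}^{1-1/p}.$$
Hence $\mu_i^{1/p}\le\mu_{i-1}^{1/p}+C_p/p$, which gives the claimed bound.

For $z_1,\dots,z_k\in(N_0)_1$, expand
$$\tau\big((h_j+d^{-1/2}y)z_1\cdots(h_j+d^{-1/2}y)z_k\big).$$
By (6.2), the terms of degree at most two in $y$ agree for $y=w_j$ and $y=c_j$. The remaining terms are $O_k(d^{-3/2})$, by Hölder's inequality. Summing over $j$, we find that $s_d=d^{-1/2}(w_1+\dots+w_d)$ satisfies
$$\tau(s_dz_1\cdots s_dz_k)=\tau(c_1z_1\cdots c_1z_k)+O_k(d^{-1/2}),$$
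uniformly in the $z_i$.

Apply (D), letting the $z_i$ be words in the generators of $B$ and in variables ranging over $(A^\omega)_1$. We obtain a semicircular $s\in M^\omega$ free from $N_0$. Any Haar unitary $u\in W^*(s)$ is free from $N_0$. In particular, $uBu^*$ is free from $A^\omega$. ∎

## 7. Proof of Theorem D

We adjoin commuting elements one at a time, in the spirit of [CIK]. Theorem A supplies the required lifting from the ultrapower.

Put $Q_0=L\mathbb F_2$ and $M_0=Q_0*W^*(v)$, where $v$ is a Haar unitary. Put $M_k=M_{k-1}*W^*(c_k)$, where $c_k$ is a standard semicircular. Then $M=\bigvee_kM_k\cong L\mathbb F_\infty$.

We construct increasing subalgebras $Q_k\subset M_k$ with $E_{M_{k-1}}(Q_k)=Q_{k-1}$. This condition implies that $E_{Q_k}=E_{Q_{k-1}}$ on $M_{k-1}$. Hence the sets
$$\mathcal F_k=\{f\in M_k:\ f\text{ a projection},\ 0<\tau(f)<1,\ E_{Q_k}(f)=\tau(f)\}$$
increase with $k$. They are nonempty, since they contain the nontrivial projections of $W^*(v)$.

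At stage $k\ge1$, choose $f_k\in\mathcal F_{k-1}$. Write $f=f_k$ and $t=\tau(f)$, and put
$$a_k=t^{-1/2}fc_kf+(1-t)^{-1/2}(1-f)c_k(1-f),\qquad Q_k=W^*(Q_{k-1},a_k).$$
Over $M_{k-1}$, the map $\eta$ of (2.1) for $a_k$ is
$$\eta(z)=\frac{\tau(fz)}t\,f+\frac{\tau((1-f)z)}{1-t}\,(1-f).$$
This equals $\tau(z)$ for $z\in Q_{k-1}$. By (W), $a_k$ is a standard semicircular and $E_{M_{k-1}}(Q_k)=Q_{k-1}$. By construction, $a_k$ commutes with $f_k$.

Each $\mathcal F_k$ is $\|\cdot\|_2$-separable. When $\mathcal F_k$ has been defined, assign a dense sequence in it to an infinite set of later stages, using disjoint sets of stages for different $k$. In this way we arrange that $\{f_k\}$ is dense in $\bigcup_k\mathcal F_k$.

Put $Q=\bigvee_kQ_k$. Then $E_Q=E_{Q_k}$ on $M_k$. Since the II₁ factor $Q_0$ is a free factor of $M$, we have $Q_0'\cap M=\mathbb C$ [P83]. Thus $Q\subset M$ and all the $Q_k\subset M_k$ are irreducible subfactors. They all have infinite index, because the powers of $v$ are orthonormal over $Q$. In particular $M_k\not\prec_{M_k}Q_k$.

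Suppose $B\ne\mathbb C$ is a subalgebra of $M^\omega$ orthogonal to $Q^\omega$. Choose a projection $f\in B$ of trace $t\in(0,1)$. Represent it by projections $e_n\in M_{k(n)}$ of trace $t$. Then
$$\lim_\omega\|E_{Q_{k(n)}}(e_n)-t\|_2=\|E_{Q^\omega}(f)-t\|_2=0 .$$
Apply Theorem A(2) in $M_{k(n)}$ to the single element $(e_n-t)/\sqrt{t(1-t)}$, with $u_0=1$. The constant $\kappa$ depends only on $t$. We obtain $e_n'\in\mathcal F_{k(n)}$ with $\lim_\omega\|e_n-e_n'\|_2=0$. By density, $f=(f_{j(n)})_n$ for suitable indices $j(n)$.

The element $a=(a_{j(n)})_n\in Q^\omega$ is a standard semicircular. It commutes with the centered element $b=f-t\in B$. Therefore
$$\tau(abab)=\tau(a^2b^2)=\tau(a^2)\tau(b^2)=t(1-t)\ne0 .$$
So $B$ is not 2-independent of $Q^\omega$. ∎
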